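\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[a4paper]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newenvironment{demo}{\medbreak\noindent{\sc Proof :}}{\hfill$\square$\medbreak}
\newenvironment{demof}[1]{\medbreak\noindent{\sc Proof of {#1} :}}{\hfill$\square$\medbreak}
\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\id{{\rm id}}
\newcommand\vol{{\rm vol}}
\newcommand\area{{\rm area}}

\begin{document}

\title{\textbf{The three-torus carries minimal conservative diffeomorphisms with positive metric entropy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract :} We construct minimal $\mathcal C^\infty$ diffeomorphisms of $\T^3$ which preserve the Lebesgue measure and have a positive Lyapunov exponent almost everywhere. They can be taken arbitrarily close to the identity. M.Herman's minimal diffeomorphism with positive entropy lives in dimension four, and a theorem of A.Katok excludes dimension two. The proof combines a renormalization scheme over a Liouville rotation with an identity between shears which turns very small translations into large ones.

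\section{Introduction}

A homeomorphism of a compact space is minimal when all its orbits are dense. Such a system has no proper subsystem, so its entropy cannot come from a horseshoe. For continuous systems this does not prevent the entropy from being positive. There are examples among subshifts \cite{HK} and, by the work of M.Rees \cite{Rees} and of F.B\'eguin, S.Crovisier and F.Le Roux \cite{BCL}, among homeomorphisms of $\T^2$. M.Herman asked whether positive entropy is compatible with minimality for diffeomorphisms (see \cite[p.~141]{Kat80}).

On surfaces the answer is negative. Ergodic measures with positive entropy are hyperbolic there, and A.Katok \cite{Kat80} showed that hyperbolic measures of $\mathcal C^2$ diffeomorphisms force periodic orbits. In dimension four the answer is positive. M.Herman \cite{Her} found an analytic volume preserving example, a skew product over a rotation whose fiber is a compact quotient of $SL_2(\R)$. D.Burguet, who used the hyperbolicity of measures to build symbolic extensions of $\mathcal C^2$ surface diffeomorphisms, pointed to this example as one of the obstacles in higher dimensions \cite{Bur}. Symbolic extensions have since been obtained in all dimensions by C.Luo and D.Yang \cite{LuY}. Concerning entropy without horseshoes in dimension three, W.Lin and X.Tian \cite{LT} recently realized minimal Cantor systems with positive entropy as isolated invariant sets of smooth diffeomorphisms. These diffeomorphisms have fixed points, and their entropy is carried by a proper invariant subset.

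The following theorem answers Herman's question in dimension three in the conservative class, with the entropy carried by the volume itself.

\begin{theo}\label{intro}
There exists a minimal volume preserving $\mathcal C^\infty$ diffeomorphism of $\T^3$ whose entropy with respect to the volume is positive.
\end{theo}

Let us describe the mechanism. Consider a skew product $(z,\theta)\mapsto(G(\theta)z,\theta+\beta)$ of $\T^2\times\T$ with $\beta$ small. Where $G$ is the identity, a small perturbation makes every orbit sweep the fiber. Where $G$ is a fixed chaotic map $g$, entropy is produced. We want the first return map to $\T^2\times[0,\beta)$ to have regions of both kinds again, so that the construction can be repeated at smaller and smaller scales. If $g$ is conjugate to its inverse, two long runs of $g$ either add up or cancel, according to the map inserted between them, and this map may depend on the phase $\theta/\beta$.

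The difficulty lies in the intervals where $G$ passes from the identity to $g$. The dynamics there is out of control, and a conservative system cannot hurry through them: the average time spent in a region is dictated by its volume. We therefore undo these transitions exactly and replace them by much narrower ones. This requires corrections of order one which depend on the phase, whereas a $\mathcal C^\infty$ small perturbation oscillating at scale $\beta$ has an amplitude smaller than any power of $\beta$. The main point of the paper is that such tiny oscillations can be amplified, exactly and conservatively, by means of shears transverse to the fibers. In particular our diffeomorphisms are not skew products in the given coordinates.

Obtaining minimality from almost periodic models goes back to D.Anosov and A.Katok \cite{AK} and to A.Fathi and M.Herman \cite{FH}. Cancellations at exceptional phases are familiar for quasiperiodic linear cocycles \cite{You}, \cite{WY}. Producing large maps out of small ones is the theme of \cite{CF}, \cite{Avi}, \cite{BT} and \cite{BGH}, where commutators and shears also play a central part. We use no result from these papers.

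Section 2 fixes the data of the construction. In Section 3 we state the Main Theorem and reduce it to one step of renormalization. The amplification is proved in Section 4, and Section 5 shows how to perform it with a small perturbation. The renormalization step is carried out in Section 6. The last section deals with flows and higher dimensions.

\section{Preliminaries}

We write $\T=\R/\Z$ and denote the points of $\T^3$ by $(z,\theta)$, with $z=(x,y)\in\T^2$. All diffeomorphisms are $\mathcal C^\infty$, and compositions are written as products. We put $X_s(x,y)=(x+s,y)$. We fix a smooth nondecreasing function $\rho:\R\to[0,1]$ which goes from $0$ to $1$ and whose derivative is supported in $(0,\frac14)$. The letters $C$ and $C_r$ stand for constants which depend only on the maps and functions fixed once and for all, and on the order of differentiability $r\geq1$ in the case of $C_r$.

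\subsection{Lyapunov exponents}

For a volume preserving diffeomorphism $F$ the limit
$$\chi^+(p,F)=\lim_{n\to+\infty}\frac1n\log\|D_pF^n\|$$
exists almost everywhere. It is the largest Lyapunov exponent. By Pesin's formula \cite{Pes}, the entropy $h_{\vol}(F)$ is the integral of the sum of the positive exponents. By Katok's theorem \cite{Kat80}, a diffeomorphism which preserves an ergodic measure without zero exponent has a periodic point.

\subsection{A reversible map of the two-torus}

A.Katok \cite{Kat79} constructed an area preserving diffeomorphism of the closed disc which has a positive exponent almost everywhere and which tends to the identity at the boundary, with all its derivatives, faster than any prescribed rate. As in that paper, this flatness allows one to transplant the map to the open rectangle $(0,\frac12)\times(0,1)\subset\T^2$ and to extend it by the identity. We get an area preserving diffeomorphism $A$ of $\T^2$, equal to the identity outside the rectangle, with $\chi^+(\cdot,A)>0$ almost everywhere in the rectangle.

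Since $A$ acts trivially on the fundamental group, it is isotopic to the identity \cite{EE}. By Moser's argument \cite{Mos} we may fix a smooth isotopy $(A_s)_{0\leq s\leq1}$ of area preserving diffeomorphisms from $\id$ to $A$. We put
$$\sigma=X_{1/2},\qquad g=\sigma A^{-1}\sigma A,\qquad \Gamma(u)=X_{-u/2}\,A^{-1}X_{u/2}\,A .$$
The map $g$ equals $A$ on one half of the torus and $\sigma A^{-1}\sigma$ on the other half. Hence $\chi^+(\cdot,g)>0$ almost everywhere. Moreover
\begin{equation}\label{rev}
\sigma g\sigma=g^{-1},\qquad \Gamma(0)=\id,\qquad\Gamma(1)=g .
\end{equation}

\subsection{The scales}

For $j\geq5$ let $n_j=2^{j!}$, $k_j=2^{-j}n_j$ and $N_j=\frac12n_j-2k_j$. Let $\beta_j$ be the value of the continued fraction $1/(n_j-1/(n_{j+1}-\cdots))$, so that
$$\frac1{\beta_j}=n_j-\beta_{j+1},\qquad \frac1{n_j}<\beta_j<\frac2{n_j}.$$
We fix a large starting level $j_0$. We put $\ell_{j_0}=q_{j_0}=\bar q_{j_0}=1$ and $m_{j_0}=0$, and for $j\geq j_0$ :
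$$\ell_{j+1}=\beta_j\ell_j,\qquad q_{j+1}=(n_j-1)q_j+\bar q_j,\qquad \bar q_{j+1}=q_{j+1}-q_j,\qquad m_{j+1}=2N_jm_j+1 .$$

\begin{lem}\label{scales}
For all $j\geq j_0$ we have $\max(1/\ell_j,m_j)\leq n_j^{2/j}$ and $q_j\ell_j\geq1$. Moreover $\kappa:=\inf_{j>j_0}m_j/q_j$ is positive.
\end{lem}

\begin{demo}
Both $1/\ell_j$ and $m_j$ are at most $n_{j_0}\cdots n_{j-1}\leq2^{2(j-1)!}=n_j^{2/j}$. Using $\ell_{j+2}=n_j\ell_{j+1}-\ell_j$, one checks by induction that $\bar q_j\leq q_j$ and $q_j\ell_j-(q_j-\bar q_j)\ell_{j+1}=1$. This gives $q_j\ell_j\geq1$. Finally $m_{j_0+1}=1$, $q_{j+1}\leq n_jq_j$ and $m_{j+1}\geq(1-2^{2-j})n_jm_j$, and the product of the numbers $1-2^{2-j}$ is positive.
\end{demo}

\subsection{Words and loops}

A \emph{word} of length $L$ is a product $K(u)$ of $L$ letters, each of which is $A$, $A^{-1}$, or $X_{cu+d}$ with $|c|\leq\frac12$ and $d\in\R$. We regard it as a family of diffeomorphisms of $\T^2$ depending on $u\in\R$. For example $\Gamma(u)$ and the constant $g$ are words of length $4$.

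At level $j$ we mark in $[0,1)$ the four points
$$t_1=k_j\beta_j,\quad t_2=t_1+N_j\beta_j,\quad t_3=t_2+2k_j\beta_j,\quad t_4=t_3+N_j\beta_j .$$
They are integer multiples of $\beta_j$, close respectively to $2^{-j}$, $\frac12-2^{-j}$, $\frac12+2^{-j}$ and $1-2^{-j}$. We define the hyperbolic set and the neutral set of parameters by
$$\mathcal H_j=[t_1+\beta_j,t_2]\cup[t_3+\beta_j,t_4],\qquad \mathcal N_j=(\beta_j,t_1)\cup(t_2+\beta_j,t_3)\cup(t_4+\beta_j,1).$$

\begin{defi}
A family $(G(t))_{t\in[0,1)}$ is a loop of level $j$ if there are words $K_1,\dots,K_4$ of length at most $8m_j$, with
$$K_1(0)=K_2(1)=K_3(0)=K_4(1)=\id,\qquad K_1(1)=K_2(0)=K_3(1)=K_4(0)=g^{m_j},$$
such that $G(t)=K_i\big(\rho(\frac{t-t_i}{\beta_j})\big)$ on $[t_i,t_i+\beta_j]$ for $i=1,\dots,4$, $G=g^{m_j}$ on $\mathcal H_j$, and $G=\id$ elsewhere.
\end{defi}

\section{Statements}

\begin{theo}\label{super}(Main Theorem)
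Every $\mathcal C^\infty$ neighborhood of the identity of $\T^3$ contains a minimal volume preserving diffeomorphism $F$ whose Lyapunov exponents at Lebesgue almost every point $p$ are
$$\chi^+(p,F)>0>-\chi^+(p,F)\qquad\text{and}\qquad 0 .$$
\end{theo}

Theorem \ref{intro} follows by Pesin's formula. We now reduce the Main Theorem to an inductive statement. Let $S_j$ be the slab $\T^2\times[0,\ell_j)$, on which we use the coordinate $t=\theta/\ell_j\in[0,1)$.

\begin{defi}
A volume preserving diffeomorphism $F$ of $\T^3$ is renormalizable at level $j$ when :
\begin{itemize}
\item every forward orbit meets $S_j$ ;
\item the first return time to $S_j$ is $q_j$ on $\{t<1-\beta_j\}$ and $\bar q_j$ on $\{t\geq1-\beta_j\}$ ;
\item the first return map is $(z,t)\mapsto(G(t)z,\ t+\beta_j \bmod 1)$ for some loop $G$ of level $j$.
\end{itemize}
\end{defi}

\begin{prop}\label{main}
Assume that $j_0$ is large enough. Let $j\geq j_0$ and let $F$ be renormalizable at level $j$. Then there is a volume preserving diffeomorphism $\Psi$ of $\T^3$, supported in the subset $\{t\in\mathcal N_j\}$ of $S_j$, such that :
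\begin{enumerate}[(i)]
\item $F\Psi$ is renormalizable at level $j+1$ ;
\item between two consecutive visits to $S_{j+1}$, every orbit of $F\Psi$ visits $S_j$ at points whose $z$-coordinates are $\frac1j$-dense in $\T^2$ ;
\item $\|\Psi-\id\|_{\mathcal C^r}\leq n_j^{-1/4}$ as soon as $j\geq j(r)$, where $j(r)$ depends only on $r$.
\end{enumerate}
\end{prop}

\begin{demof}{Theorem \ref{super} assuming Proposition \ref{main}}
The translation $F_{j_0}(z,\theta)=(z,\theta+\beta_{j_0})$ is renormalizable at level $j_0$, with empty words and $G\equiv\id$. Proposition \ref{main} provides inductively diffeomorphisms $\Psi_j$ such that $F_{j+1}=F_j\Psi_j$ is renormalizable at level $j+1$. The support of $\Psi_j$ lies in $\T^2\times(\ell_{j+1},\ell_j)$, so these supports are disjoint. By (iii) the products $\Theta_j=\Psi_j\Psi_{j+1}\cdots$ converge in the $\mathcal C^\infty$ topology. The limits are bijective with Jacobian $1$, hence are volume preserving diffeomorphisms. We put
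$$F=F_{j_0}\Theta_{j_0}.$$
By (iii) again, $F$ tends to the identity in the $\mathcal C^\infty$ topology when $j_0$ goes to infinity.

For every $j$ we have $F=F_j\Theta_j$, where $\Theta_j$ preserves $S_j$ and is the identity outside $S_j$. Therefore every forward orbit of $F$ meets $S_j$ infinitely often, and the excursion of $F$ from a point $p\in S_j$ back to $S_j$ is the excursion of $F_j$ from $\Theta_j(p)$. Note that $\Theta_j$ is the identity on $\{t\in\mathcal H_j\}$ and on the torus $\Sigma=\T^2\times\{0\}$.

\medskip
\emph{Minimality.} Let $Z$ be a minimal set of $F$. By (ii), for every $j$ the set $Z\cap S_j$ has a $\frac1j$-dense projection to $\T^2$. Since $\ell_j\to0$, we get $\Sigma\subset Z$. The first return of $\Sigma$ to $S_j$ is the torus $\T^2\times\{\ell_{j+1}\}$. Thus $Z$ contains the boundary of $S_{j+1}$ for all $j\geq j_0$.

Suppose that the complement of $Z$ has a connected component $V$. It is open and nonempty. Some iterate of $V$ meets $S_{j+1}$. This iterate is connected and avoids the boundary of $S_{j+1}$, so it is contained in $S_{j+1}$. Hence $\vol(V)\leq\ell_{j+1}$ for all $j$, which is absurd. Therefore $Z=\T^3$.

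\medskip
\emph{Exponents.} Fix $\lambda>0$ and let $a(\lambda)=\area\{\chi^+(\cdot,g)>\lambda\}$. For $j>j_0$ we consider
$$Z_j=\{z:\ \|D_zg^{jm_j}\|\geq e^{\lambda jm_j}\},\qquad \mathcal H'_j=\{t:\ t+i\beta_j\in\mathcal H_j\ \text{ for }0\leq i<j\}.$$
We have $\liminf_j\area(Z_j)\geq a(\lambda)$. The length of $\mathcal H'_j$ is $2(N_j-j)\beta_j$, which goes to $1$. For $t\in\mathcal H'_j$ and all $z\in\T^2$ we have, in the coordinates of $S_j$,
$$F^{jq_j}(z,t)=(g^{jm_j}z,\ t+j\beta_j).$$
Consequently $\|DF^{jq_j}\|\geq e^{\lambda jm_j}$ on the subset $E_j=Z_j\times\mathcal H'_j$ of $S_j$. Let $D=\max(\|DF\|,\|DF^{-1}\|)$. By the chain rule, on the union of the sets $F^iE_j$, $0\leq i<q_j$, we have
$$\frac1{jq_j}\log\|DF^{jq_j}\|\geq\kappa\lambda-\frac{2\log D}{j}.$$
These sets are disjoint, because $q_j$ is the first return time on $E_j$. As $q_j\ell_j\geq1$, the volume of their union is at least $a(\lambda)-o(1)$. The left member converges almost everywhere to $\chi^+(\cdot,F)$, so that
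$$\vol\{\chi^+(\cdot,F)\geq\kappa\lambda\}\geq a(\lambda).$$
Letting $\lambda$ go to $0$, we obtain $\chi^+(\cdot,F)>0$ almost everywhere. Since $F$ has no periodic point, every ergodic measure has a zero exponent by Katok's theorem. The sum of the three exponents is zero, and this concludes the proof.
\end{demof}

\section{Amplification of translations}

Let $\mathcal D$ be the group of volume preserving diffeomorphisms of $\T^2\times\R$ which commute with $(z,\varphi)\mapsto(z,\varphi+1)$. We call $\varphi$ the \emph{phase}. For smooth periodic functions $a(\varphi)$, $u(y,\varphi)$ and $\tau(y)$ we consider the following elements of $\mathcal D$ :
\begin{align*}
X[a](x,y,\varphi)&=(x+a(\varphi),y,\varphi), & S[u](x,y,\varphi)&=(x+u(y,\varphi),y,\varphi),\\
Y[a](x,y,\varphi)&=(x,y+a(\varphi),\varphi), & P[\tau](x,y,\varphi)&=(x,y,\varphi+\tau(y)).
\end{align*}
Our aim is to write $X[a]$ as a short product in which every factor either commutes with all translations of the phase or is extremely small.

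\subsection{Step functions}

Let $\mu(s)=\sup_{|\xi|\geq s}|\widehat{\rho'}(\xi)|$ for $s\geq0$, where $\widehat{\rho'}(\xi)=\int\rho'(\varphi)e^{-2i\pi\xi\varphi}d\varphi$. The function $\mu$ is nonincreasing and rapidly decreasing, and $\mu(0)=1$. It is positive because $\widehat{\rho'}$ is a nonzero entire function. For $0<\omega\leq\frac12$ and $a:\T\to\R$ with Fourier coefficients $\hat a(\nu)$, we put
$$\|a\|_\omega=\sum_{\nu\in\Z}|\hat a(\nu)|\ \mu(\omega|\nu|)^{-1/2}.$$
This norm is invariant by translations. The weight $\mu^{-1/2}$ is at least $1$ and grows faster than any polynomial, so that
\begin{equation}\label{cr}
\sup|a|\leq\|a\|_\omega,\qquad\|a\|_{\mathcal C^r}\leq C_r\,\omega^{-r}\|a\|_\omega .
\end{equation}

A \emph{step function of scale $\omega$} is a function on $\T$ which is given on $[0,1]$ by
$$a(\varphi)=d+\sum_{i=1}^4c_i\,\rho\Big(\frac{\varphi-\varphi_i}{\omega_i}\Big),$$
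with $|c_i|\leq1$, $\sum_ic_i=0$, $\omega\leq\omega_i\leq1$ and $[\varphi_i,\varphi_i+\frac{\omega_i}4]\subset[0,1]$. As $X[a]$ depends only on $a$ modulo $1$, we always take $d\in[0,1)$.

\begin{lem}\label{step}
A step function of scale $\omega$ satisfies $\|a\|_\omega\leq C\log(1/\omega)$.
\end{lem}

\begin{demo}
We have $|\hat a(0)|\leq5$. Computing the Fourier coefficients of $a'$, we get for $\nu\neq0$
$$2\pi|\nu|\,|\hat a(\nu)|\leq\sum_i|\widehat{\rho'}(\omega_i\nu)|\leq4\mu(\omega|\nu|).$$
Hence $\|a\|_\omega\leq5+2\sum_{\nu\geq1}\mu(\omega\nu)^{1/2}/\nu$. The terms with $\nu\leq1/\omega$ contribute $O(\log(1/\omega))$, and the others $O(1)$.
\end{demo}

\subsection{Lemma of Fourier analysis}

A function with zero mean can be written as a single difference $c(\cdot+s)-c$, but the small divisors cause a loss which would be fatal here. With two differences there is no loss. The averaging argument below is due to G.Meisters and W.Schmidt \cite{MS}, who used three differences in $L^2$.

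\begin{lem}\label{diff}
There is a universal constant $C_0\geq1$ with the following property. If $\|a\|_\omega<\infty$, there exist $s_1,s_2\in[0,1]$ and real functions $a_1,a_2$ on $\T$ such that
$$a=\hat a(0)+\sum_{i=1,2}\big(a_i(\cdot+s_i)-a_i\big),\qquad\|a_i\|_\omega\leq C_0\|a\|_\omega .$$
\end{lem}

\begin{demo}
For $\nu\neq0$ put $e_\nu(s)=e^{2i\pi\nu s}-1$ and $D_\nu(s_1,s_2)=(|e_\nu(s_1)|^2+|e_\nu(s_2)|^2)^{1/2}$. The integral of $1/D_\nu$ over $[0,1]^2$ is finite and does not depend on $\nu$. Let $C_0\geq1$ be a bound for it. By Fubini's theorem we can choose $(s_1,s_2)$ such that no $D_\nu$ vanishes and
$$\sum_{\nu\neq0}|\hat a(\nu)|\,\mu(\omega|\nu|)^{-1/2}D_\nu^{-1}\leq C_0\|a\|_\omega .$$
It remains to put $\hat a_i(0)=0$ and $\hat a_i(\nu)=\hat a(\nu)\,\overline{e_\nu(s_i)}\,D_\nu^{-2}$.
\end{demo}

\subsection{An identity between shears}

We fix three smooth functions on $\T$. The first one, $\zeta:\T\to[0,1]$, equals $1$ on $[-\frac15,\frac15]$ and vanishes outside $[-\frac3{10},\frac3{10}]$. We write $\bar\zeta$ for its mean. The two others are real functions with $\psi_1(y)=y$ on $[-\frac25,\frac25]$ and $\psi_2(y)=y$ on $[\frac1{10},\frac9{10}]$.

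\begin{defi}
Let $\Lambda\geq1$. A simple map of size $\Lambda$ is one of the following elements of $\mathcal D$, or is obtained from (c) or (d) by exchanging the roles of $x$ and $y$ :
\begin{enumerate}[(a)]
\item $(z,\varphi)\mapsto(A^{\pm1}z,\varphi)$ ;
\item $(z,\varphi)\mapsto(z+v,\varphi)$, with $v\in\R^2$ and $|v|\leq\Lambda$ ;
\item $S[\Lambda\psi]$, where $\psi(y)$ is $-\psi_1$, $\psi_2$ or $\psi_1-\psi_2$ ;
\item $P[\tau]$, where $\tau=s(\zeta-\bar\zeta)$ and $|s|\leq1$.
\end{enumerate}
\end{defi}

\begin{lem}\label{shear}
Let $c:\T\to[-\frac1{10},\frac1{10}]$ be smooth and let $s\in[0,1]$. Put $c_1=c(\cdot+s)$, $c_2=c(\cdot+s\bar\zeta)$ and $\tau=s(\zeta-\bar\zeta)$. Then $X[\Lambda(c_1-c)]$ is the product of the three maps
$$Y[-c]\,S[-\Lambda\psi_1]\,Y[c],\qquad Y[-c_1]\,S[\Lambda\psi_2]\,Y[c_1],\qquad P[-\tau]\,Y[-c_2]\,S[\Lambda(\psi_1-\psi_2)]\,Y[c_2]\,P[\tau].$$
\end{lem}

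\begin{demo}
For any function $u(y,\varphi)$ we have
$$Y[-c]S[u]Y[c]=S\big[u(y+c(\varphi),\varphi)\big],\qquad P[-\tau]S[u]P[\tau]=S\big[u(y,\varphi+\tau(y))\big].$$
Put $\tilde c=c_2(\varphi+\tau(y))=c(\varphi+s\zeta(y))$. Since $S[u]S[u']=S[u+u']$, the product of the three maps is $S[\Lambda u]$ with
$$u=\big(\psi_1(y+\tilde c)-\psi_1(y+c(\varphi))\big)+\big(\psi_2(y+c_1(\varphi))-\psi_2(y+\tilde c)\big).$$
We claim that the first bracket equals $\tilde c-c(\varphi)$. If $\zeta(y)=0$, both expressions vanish. Otherwise $y\in[-\frac3{10},\frac3{10}]$, and both arguments of $\psi_1$ lie in the interval where $\psi_1$ is the identity. In the same way the second bracket equals $c_1(\varphi)-\tilde c$, since either $\zeta(y)=1$ or $y\in[\frac15,\frac45]$. Therefore $u=c_1-c$.
\end{demo}

The map produced by this lemma is again a translation depending only on the phase. This is what allows us to repeat the operation.

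\begin{prop}\label{ampli}
Let $\Lambda\geq C_0$, let $\|a\|_\omega\leq\Lambda/(10C_0)$ and let $d\geq0$ be an integer. Then $X[a]$ is a product of at most $2\cdot12^d$ maps, each of which is either simple of size $\Lambda$, or of the form $X[c]$ or $Y[c]$ with
$$\|c\|_\omega\leq(C_0/\Lambda)^d\,\|a\|_\omega .$$
\end{prop}

\begin{demo}
Apply Lemma \ref{diff} to $a$, and then Lemma \ref{shear} to the two functions $c=a_i/\Lambda$, which are bounded by $\frac1{10}$. Together with the constant translation $X[\hat a(0)]$, this expresses $X[a]$ as a product of $11$ simple maps and $12$ maps $Y[c]$ with $\|c\|_\omega\leq(C_0/\Lambda)\|a\|_\omega$. These functions $c$ satisfy again the hypothesis of the proposition, and the same decomposition holds with $x$ and $y$ exchanged. After $d$ rounds we have $12^d$ small translations and $11(1+12+\dots+12^{d-1})<12^d$ simple maps.
\end{demo}

\section{Transmission through a slab}

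We now perform the maps of $\mathcal D$ along the orbits of a slow translation. Let $\eta>0$ and let $R(z,\theta)=(z,\theta+\eta)$ on $\T^2\times\R$. For $\Phi\in\mathcal D$ we denote by $\Phi^\eta$ the map $\Phi$ read in the coordinate $\theta=\eta\varphi$. It commutes with $R$. Given an interval $I=[\theta_-,\theta_+]$, a point is on the left of $I$ if $\theta\leq\theta_-$ and on the right of $I$ if $\theta\geq\theta_+$.

\begin{defi}
A volume preserving diffeomorphism $\Psi$ of $\T^2\times\R$, supported in the interior of $\T^2\times I$, transmits $\Phi$ through $I$ with step $\eta$ when :
\begin{itemize}
\item every forward orbit of $R\Psi$ reaches the right of $I$ ;
\item if $p$ is on the left of $I$ and $(R\Psi)^np$ is on the right of $I$, then $(R\Psi)^np=R^n\Phi^\eta(p)$.
\end{itemize}
\end{defi}

\begin{lem}\label{concat}
If $\Psi_1$ transmits $\Phi_1$ through $I_1=[\theta_0,\theta_1]$ and $\Psi_2$ transmits $\Phi_2$ through $I_2=[\theta_1,\theta_2]$, then $\Psi_2\Psi_1$ transmits $\Phi_2\Phi_1$ through $I_1\cup I_2$.
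\end{lem}

\begin{demo}
An orbit of $R\Psi_2\Psi_1$ follows $R\Psi_1$ as long as $\theta<\theta_1$. Once $\theta\geq\theta_1$, it stays in this region and follows $R\Psi_2$. This gives the first property. Let $p$ be on the left of $I_1$, and let $p_1=R^{k}\Phi_1^\eta(p)$ be the first point of its orbit with $\theta\geq\theta_1$. Then $R^{-1}p_1$ is on the left of $I_2$ and is sent to $p_1$ by $R\Psi_2$. So the $n$-th point of the orbit, when it is on the right of $I_2$, equals $R^{n-k+1}\Phi_2^\eta R^{k-1}\Phi_1^\eta(p)=R^n(\Phi_2\Phi_1)^\eta(p)$.
\end{demo}

\begin{lem}\label{elem}
Let $I$ be an interval of length $h$, with $20\eta\leq h\leq1$.
\begin{enumerate}[(1)]
\item A simple map of size $\Lambda$ is transmitted through $I$ by some $\Psi$ which satisfies
$$\|\Psi-\id\|_{\mathcal C^r}\leq C_r\,\Lambda\,\eta\, h^{-r-1}\qquad\text{for all $r$ such that }\eta h^{-r-1}\leq1 .$$
\item The maps $X[c]$ and $Y[c]$ are transmitted through $I$ by some $\Psi$ which satisfies
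$$\|\Psi-\id\|_{\mathcal C^r}\leq C_r\,\eta^{-r}\|c\|_{\mathcal C^r}\qquad\text{for all }r.$$
\end{enumerate}
\end{lem}

\begin{demo}
Let $f(\theta)=\rho\big(\frac{\theta-\theta_-}h-\frac13\big)$ and $\delta f(\theta)=f(\theta+\eta)-f(\theta)$. Their derivatives of order $k$ are respectively $O(h^{-k})$ and $O(\eta h^{-k-1})$. In each case we will exhibit a volume preserving diffeomorphism $H$ which moves $\theta$ by at most $\eta$, equals the identity for $\theta\leq\theta_-+\frac h3$, and equals $\Phi^\eta$ for $\theta\geq\theta_-+\frac{2h}3$. Then
$$\Psi=R^{-1}HRH^{-1}$$
is supported in the interior of $\T^2\times I$, because $\Phi^\eta$ commutes with $R$. It transmits $\Phi$, because $(R\Psi)^n=HR^nH^{-1}$.

For a simple map of type (a), say $A$, we take $H(z,\theta)=(A_{f(\theta)}z,\theta)$. Then $\Psi(z,\theta)=(A_{f(\theta+\eta)}A_{f(\theta)}^{-1}z,\theta)$. We can write $A_{s'}A_s^{-1}z-z=(s'-s)E(z,s,s')$ with a fixed smooth function $E$, and the estimate follows from the Leibniz rule.

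For the types (b) and (c), the map $H$ adds to $z$ the vector $f(\theta)v$, respectively $f(\theta)(\Lambda\psi(y),0)$. Then $\Psi$ is given by the same formula with $\delta f$ in place of $f$, whence the estimate.

For the type (d), the function $\tau$ has zero mean, so it has a periodic primitive $\mathcal T$ with $\mathcal T(0)=0$. Let $H$ be the time one map of the vector field
$$V=\eta\,\big(f(\theta)\tau(y)\,\partial_\theta-f'(\theta)\mathcal T(y)\,\partial_y\big).$$
This field is divergence free. It vanishes for $\theta\leq\theta_-+\frac h3$ and equals $\eta\tau(y)\partial_\theta$ for $\theta\geq\theta_-+\frac{7h}{12}$. As $|\tau|\leq1$, the map $H$ has the required properties. We have $\|V\|_{\mathcal C^r}\leq C_r\eta h^{-r-1}\leq C_r$. Hence $H^{\pm1}-\id$, and then $\Psi-\id$, are bounded in the $\mathcal C^r$ norm by $C_r\eta h^{-r-1}$.

Finally, for $X[c]$ the map $H$ adds $f(\theta)c(\theta/\eta)$ to $x$. As $c$ is periodic, $\Psi$ adds $\delta f(\theta)c(\theta/\eta)$ to $x$. This gives (2), and the case of $Y[c]$ is identical.
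\end{demo}

Combining this lemma with the amplification, we obtain the tool needed at level $j$.

\begin{prop}\label{insert}
Let $j\geq j_0$, with $j_0$ large enough, and let $I$ be an interval of length between $n_j^{-3/j}$ and $1$. Let $W(\varphi)$ be a product of at most $n_j^{3/j}$ factors, each of which is $A^{\pm1}$, or $X_{a(\varphi)}$ with $a$ a step function of scale $\beta_{j+1}$. Then the map $(z,\varphi)\mapsto(W(\varphi)z,\varphi)$ is transmitted through $I$ with step $\eta=\ell_{j+1}$ by some $\Psi$ such that $\|\Psi-\id\|_{\mathcal C^r}\leq n_j^{-1/4}$ whenever $j\geq j(r)$.
\end{prop}

\begin{demo}
Write $n=n_j$ and put $\omega=\beta_{j+1}$, $\Lambda=n^{1/2}$ and $d=j^2$. By Lemma \ref{scales}, and since $n_{j+1}=n^{j+1}$, we have
$$n^{-2}\leq\eta\leq2/n,\qquad \omega\geq n^{-j-1}.$$
By Lemma \ref{step} the step functions satisfy $\|a\|_\omega\leq C(j+1)\log n$, which is less than $\Lambda/(10C_0)$ for large $j$. We apply Proposition \ref{ampli} to each factor $X[a]$. Recall that $n^{1/j}=2^{(j-1)!}$. For large $j$, the map to be transmitted becomes a product of at most
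$$2\cdot12^{j^2}n^{3/j}\leq n^{4/j}$$
maps. Each of them is simple of size $\Lambda$, or is a translation $X[c]$ or $Y[c]$ with $\|c\|_\omega\leq n^{-j^2/3}$.

We cut $I$ into as many equal intervals as there are factors. Their length $h$ is at least $n^{-7/j}\geq20\eta$. We transmit the factors one after the other by Lemma \ref{elem}, and we compose by Lemma \ref{concat}. The supports are disjoint, so Lemma \ref{elem} and (\ref{cr}) give, for $j$ large in terms of $r$,
$$\|\Psi-\id\|_{\mathcal C^r}\leq C_r\max\Big(n^{-\frac12+\frac{7(r+1)}j},\ n^{r(j+3)-\frac{j^2}3}\Big)\leq n^{-1/4}.$$
\end{demo}

\section{Renormalization}

This section contains the proof of Proposition \ref{main}. We omit the index $j$, and a prime refers to level $j+1$. Thus $\beta'=\beta_{j+1}$, $m'=2mN+1$, and $t_1',\dots,t_4'$ are the marked points of level $j+1$. Let $\hat F$ be the first return map of $F$ to $S_j$, let $G$ be its loop, and let $K_1,\dots,K_4$ be the words of $G$. We put $\eta=\ell_{j+1}$. The phase
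$$\varphi=\theta/\eta=t/\beta$$
coincides on $S_{j+1}=\{t<\beta\}$ with the coordinate of level $j+1$.

\medskip
\noindent\underline{\textbf{First step :} we choose the corrections.}
\medskip

Consider the words
$$B_1(u)=K_2(u)\,g^{m(N-1)}K_1(u),\qquad B_2(u)=K_4(u)\,g^{m(N-1)}K_3(u).$$
They are equal to $g^{mN}$ at $u=0$ and at $u=1$. For $\varphi\in[0,1]$ we put
$$u_0=\rho(\varphi),\qquad u_i=\rho\Big(\frac{\varphi-t_i'}{\beta'}\Big)\quad(i=1,\dots,4).$$
An orbit of $\hat F$ starting at $t=\beta\varphi$, with $\varphi\in[0,1)$, visits the points $\beta(\varphi+k)$. The marked points are multiples of $\beta$. So the orbit undergoes $B_1(u_0)$ when it crosses $[t_1,t_2+\beta)$, and $B_2(u_0)$ when it crosses $[t_3,t_4+\beta)$. The function $u_0$ varies over a macroscopic interval of phases, and we want to replace it by the much steeper function $u_1$.

Neither function is periodic, so we introduce
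$$v_0=u_0-\rho(\varphi-\tfrac12),\qquad v_1=u_1-\rho(\varphi-\tfrac12),\qquad b=1-u_1+u_2-u_3+u_4 .$$
These are step functions of scale $\beta'$. On $[0,\frac12]$ we have $v_0=u_0$ and $v_1=u_1$. On $[\frac12,1]$ we have $u_0=u_1=1$ and $v_0=v_1$. Consequently, for any word $K$ and all $\varphi\in[0,1]$,
\begin{equation}\label{diag}
K(v_0)^{-1}K(v_1)=K(u_0)^{-1}K(u_1),\qquad K(v_1)K(v_0)^{-1}=K(u_1)K(u_0)^{-1}.
\end{equation}
We define three corrections, depending on $\varphi\in\T$ :
\begin{align*}
W_0&=K_1(v_0)^{-1}K_1(v_1),\\
W_1&=K_3(v_0)^{-1}K_3(v_1)\ X_{b/2}\ K_2(v_1)K_2(v_0)^{-1},\\
W_2&=\Gamma(1-b)\ X_{-b/2}\ K_4(v_1)K_4(v_0)^{-1}.
\end{align*}
Each of them is a product of at most $32m+5\leq n_j^{3/j}$ factors of the kind allowed in Proposition \ref{insert}.

\medskip
\noindent\underline{\textbf{Second step :} we insert the corrections in the neutral set.}
\medskip

The three components of $\mathcal N_j$ have length at least $2^{-j}-2\beta$. In each of them we choose an interval of length $2^{-j-1}$, at distance more than $\beta$ from the ends. Let $I_0,I_1,I_2$ be these intervals, from left to right, read in the coordinate $\theta=\ell_jt$. By Lemma \ref{scales}, half of their length is at least $n_j^{-3/j}$. Over $\mathcal N_j$ the map $\hat F$ is the translation $R$ of step $\eta$, except at the last step before $t=1$, which starts on the right of $I_2$.

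By Proposition \ref{insert} we transmit $W_0$ through the right half of $I_0$, then $W_1$ through $I_1$ and $W_2$ through $I_2$. Through the left half of $I_0$ we transmit the translation by the vector $v=(j,1)$, using the map $H(z,\theta)=(z+f(\theta)v,\theta)$ of the proof of Lemma \ref{elem}. As $v\in\Z^2$, the transmitted map is the identity. Let $\Psi$ be the product of these four diffeomorphisms. It is supported in $\{t\in\mathcal N_j\}$, and it satisfies (iii) by Proposition \ref{insert} and Lemma \ref{elem}.

Since $\Psi$ is supported in $S_j$, every forward orbit of $F\Psi$ meets $S_j$, and the first return map is $\hat F\Psi$. An orbit of $\hat F\Psi$ coming from $S_{j+1}$ crosses the left half of $I_0$ at points $(z+f(\theta)v,\theta)$, where $\theta$ runs along an arithmetic progression of step $\eta$. The function $f$ goes from $0$ to $1$ with increments at most $C\eta\, n_j^{3/j}=o(j^{-2})$. The closed curve $z+[0,1]v$ is $\frac1{2j}$-dense in $\T^2$. This proves (ii) for $j$ large.

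\medskip
\noindent\underline{\textbf{Third step :} we compute the first return to $S_{j+1}$.}
\medskip

Outside the intervals $I_i$ the map $\hat F\Psi$ increases $t$ by $\beta$ modulo $1$, and every orbit leaves each $I_i$ by the right. Hence every forward orbit of $F\Psi$ meets $S_{j+1}$.

Consider an orbit of $\hat F\Psi$ starting at $(z,t)$, with $t=\beta\varphi$ and $\varphi\in[0,1)$. The transmitted maps preserve the phase. So, whenever the orbit is outside the intervals $I_i$, its coordinate $t$ is the same as for the rotation by $\beta$. It returns to $S_{j+1}$ after $k$ steps, where $k$ is the least integer with
$$\varphi+k\geq1/\beta=n_j-\beta' .$$
Thus $k=n_j$ if $\varphi<1-\beta'$, and $k=n_j-1$ otherwise. The new phase is $\varphi+\beta'$ modulo $1$. The last step starts in $\{t\geq1-\beta\}$ and all the others in $\{t<1-\beta\}$, and $\Psi$ preserves these two sets. The return time for $F\Psi$ is therefore $(k-1)q_j+\bar q_j$, which is $q_{j+1}$ in the first case and $\bar q_{j+1}$ in the second.

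During this excursion $z$ is replaced by $G'(\varphi)z$, where $G'=W_2\,B_2(u_0)\,W_1\,B_1(u_0)\,W_0$. By (\ref{diag}) all the factors involving $u_0$ cancel, and we are left with
$$G'=\Gamma(1-b)\ X_{-b/2}\ B_2(u_1)\ X_{b/2}\ B_1(u_1).$$
Let us check that $G'$ is a loop of level $j+1$. Outside the four intervals $[t'_i,t'_i+\beta']$ we have $u_1\in\{0,1\}$, so that $B_1(u_1)=B_2(u_1)=g^{mN}$. On $\mathcal H_{j+1}$ we have $b=0$, and
$$G'=g\cdot g^{2mN}=g^{m'}.$$
On the remaining part we have $b=1$, and (\ref{rev}) gives
$$G'=\sigma g^{mN}\sigma g^{mN}=\id .$$
On $[t'_i,t'_i+\beta']$ we have $G'=K'_i(u_i)$, with
\begin{align*}
K'_1(u)&=\Gamma(u)\,X_{-(1-u)/2}\,B_2(u)\,X_{(1-u)/2}\,B_1(u),\\
K'_2(u)=K'_4(u)=K'_3(1-u)&=\Gamma(1-u)\,X_{-u/2}\,g^{mN}X_{u/2}\,g^{mN}.
\end{align*}
These words take the required values at $0$ and $1$. Their length is at most $6+32m+8mN\leq8m'$. This proves (i) and completes the proof of Proposition \ref{main}. \hfill$\square$

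\section{Beyond diffeomorphisms of the three-torus}

\subsection{Flows}

A smooth flow with positive entropy on a closed three-manifold has a periodic orbit. Indeed an ergodic measure with positive entropy has only one zero exponent by Ruelle's inequality, and the theorem of Z.Lian and L.-S.Young \cite{LY} applies. The dimension in the next statement is therefore the lowest possible.

\begin{coro}
The torus $\T^4$ carries a minimal $\mathcal C^\infty$ flow which preserves a smooth volume and has positive entropy with respect to it.
\end{coro}

\begin{demo}
Take the suspension, with constant roof $1$, of a diffeomorphism $F$ given by the Main Theorem. It is minimal, it preserves a smooth volume, and its entropy is $h_{\vol}(F)$. If $F$ is close enough to the identity, it is isotopic to the identity, and the suspension manifold is diffeomorphic to $\T^4$.
\end{demo}

\subsection{Higher dimensions and large entropy}

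The same construction gives minimal volume preserving diffeomorphisms of $\T^d$ with $\chi^+>0$ almost everywhere, for any $d\geq3$. One replaces the fiber by $\T^2\times\T^{d-3}$ and lets all the maps act trivially on the second factor, except for the translation used in (ii). For this translation one takes $v=(j^{d-2},\dots,j,1)$, which generates a $C/j$-dense closed curve.

The iterates of a minimal homeomorphism of a connected space are minimal. The entropy in Theorem \ref{intro} can thus be made arbitrarily large.

\subsection{Remaining questions}

We do not claim that the volume is ergodic for our examples, the map $g$ itself having two invariant halves. The construction uses flat cut-off functions and gives no information on the analytic case. Finally, the amplification uses both circle directions of the fiber. It does not apply as it stands to the other manifolds with a locally free circle action, such as $S^3$.

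\end{document}
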